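\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\Cp}{\mathbb C_p}\newcommand{\bT}{\mathbb T}\newcommand{\bE}{\mathbb E}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}\newcommand{\cW}{\mathcal W}\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}\newcommand{\bV}{\mathbf V}\newcommand{\bD}{\mathbf D}
\newcommand{\m}{\mathfrak m}\newcommand{\fq}{\mathfrak q}\newcommand{\fa}{\mathfrak a}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ex}{\mathrm{ex}}\newcommand{\ev}{\mathrm{ev}}\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tH}{\widetilde H}\newcommand{\GS}{G_{\Q,S}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Spec}{Spec}
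\DeclareMathOperator{\depth}{depth}
\newcommand{\sm}[4]{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{subsection}

\title[Completed cohomology and big $R=\bT$]{A $q$-expansion principle for completed cohomology, and big $R=\bT$ at Eisenstein primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Colmez's functor carries the completed cohomology of modular curves, with the operators $U_\ell$ at the tame primes set to zero, to the dual of the algebra generated by the Hecke operators and the global Galois group. This holds for every prime $p$ and every residual representation. At Eisenstein maximal ideals with $p\ge5$, we identify that algebra with the universal Cayley--Hamilton algebra. In particular, the big Hecke algebra is the universal pseudodeformation ring, integrally and with no hypothesis on Galois cohomology. It is always Gorenstein, and we determine when it is a complete intersection.
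\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}
Let $\bar\rho=\bar\chi_1\oplus\bar\chi_2$ be an odd reducible mod $p$ representation of $G_\Q$. There are two basic questions about the modular forms that lift it.
\begin{itemize}
\item Is their Hecke algebra equal to the pseudodeformation ring of $\bar\rho$?
\item How do the Hecke operators and $G_\Q$ act on the cohomology of modular curves, given that multiplicity one can fail?
\end{itemize}
The modularity theorems of \cite{SW,Pan,DT} do not see nilpotent elements. Integral answers to the first question have usually required some group of extensions between the $\bar\chi_i$ to be one-dimensional, as in \cite{CE,BK,Deo23}. Hsu, Wake, and Wang-Erickson \cite{HWWE} go beyond this for $\omega\oplus1$ in weight two and level $\ell_0\ell_1$, where the Hecke algebra is not Gorenstein. They obtain $R=\bT$ when a computable invariant bounds the rank of $R$ by three.

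In this paper we answer both questions for the whole modular tower, where the weight and the ramification at a finite set of primes are unrestricted. Our answer to the second question holds for all residual representations, reducible or not, and we use it to answer the first.

\subsection{Main results}
Let $p$ be any prime, let $S\ni p$ be a finite set of primes, and let $N$ be the product of the primes in $S\smallsetminus\{p\}$. Let $Y_n$ be the modular curve over $\overline\Q$ of level $K(p^n)K_1(N^n)$, and put
\[
\tH=\varinjlim_n H^1(Y_n,\Q_p/\Z_p),\qquad
\cH=\{h\in\tH: U_\ell h=0\text{ for all }\ell\mid N\}.
\]
These groups carry commuting actions of $\GS$ and $\GL_2(\Q_p)$. The big Hecke algebra $\bT$ is the closed subalgebra of $\End(\tH)$ generated by $T_\ell$ and $S_\ell^{\pm1}$ for $\ell\notin S$. Let $\bE$ be the closed subalgebra generated by $\bT$ and $\GS$.

Colmez's functor produces from $\cH$ a representation $\bV(\cH)$ of the decomposition group $G_p$. We write $\sigma_\loc$ for this action of $\sigma\in G_p$. It commutes with the action of $\bE$, and hence with the global action of $\sigma$. The following theorem is an \'etale counterpart of the duality $(t,f)\mapsto a_1(tf)$ between Hecke operators and cusp forms.

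\begin{thm}\label{thmA}
There is a homomorphism $\kappa:\bV(\cH)\to\Q_p/\Z_p$, given by a first Fourier coefficient, such that $\kappa(\sigma_\loc\sigma v)=\kappa(v)$ for $\sigma\in G_p$ and the pairing
\[
\bE\times\bV(\cH)\to\Q_p/\Z_p,\qquad (e,v)\mapsto\kappa(ev),
\]
is perfect. Thus the Pontryagin dual of $\bV(\cH)$ is $\bE$, with the global Galois group acting by multiplication on one side and the local one on the other.
\end{thm}

Emerton \cite{Eme11} described completed cohomology at non-Eisenstein maximal ideals, under a condition at $p$. Colmez and Wang \cite{CW} gave a second proof. It covers all non-Eisenstein ideals after inverting $p$, and those that are generic at $p$ integrally. At Eisenstein ideals, Pan \cite{Pan} proved a form of local-global compatibility that does not determine multiplicities. Theorem \ref{thmA} is integral and has no exceptions. It includes Eisenstein ideals, scalar restriction to $G_p$, and $p=2$.

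Now let $p$ be odd, let $k$ be a finite field of characteristic $p$, and let $\cO=W(k)$. Let $\bar\chi_1,\bar\chi_2:\GS\to k^\times$ be characters such that $\bar\chi=\bar\chi_1/\bar\chi_2$ is odd, and put
\[
r=\dim_kH^1(\GS,\bar\chi),\qquad s=\dim_kH^1(\GS,\bar\chi^{-1}).
\]
Let $R$ be the universal pseudodeformation $\cO$-algebra of $\bar\chi_1\oplus\bar\chi_2$, with no condition on the determinant or at the primes of $S$. Let $E$ be the universal Cayley--Hamilton quotient of $R[[\GS]]$. We write $\bT_\m$, $\bE_\m$, and $\cH_\m$ for the summands of $\bT\otimes\cO$, $\bE\otimes\cO$, and $\cH\otimes\cO$ belonging to $\bar\chi_1\oplus\bar\chi_2$.

\begin{thm}\label{thmB}
Assume that $p\ge5$, or that $p=3$ and $\bar\chi|_{G_3}\ne\omega$.
\begin{enumerate}
\item The natural maps $R\to\bT_\m$ and $E\to\bE_\m$ are isomorphisms. In particular, $R$ is reduced and $\bV(\cH_\m)$ is dual to $E$.
\item The ring $\bT_\m$ is Gorenstein of dimension $4$, and $\bE_\m$ is a maximal Cohen--Macaulay module over it.
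\item The ring $\bT_\m$ is a complete intersection if and only if $\min(r,s)=1$.
\end{enumerate}
\end{thm}

The closest earlier results are those of Deo \cite{Deo23}, under a cyclicity hypothesis, and of Zhang \cite{Zha}. Zhang proves that $\dim R=4$, and that modular points are Zariski dense if $\bar\chi|_{G_p}\ne\omega^{\pm1}$. He records the reducedness of $R$ as open \cite[Rem.~1.2.8]{Zha}. We use his dimension theorem, and we use his density theorem when $\bar\chi|_{G_p}=1$. Examples where $R$ is not a complete intersection were found in \cite{Deo22}.

In the setting of \cite{HWWE}, we have $\bar\chi=\omega$ and $S=\{p,\ell_0,\ell_1\}$, so $r=3$ and $s\ge2$. Even density was unknown in this case. Theorem \ref{thmB} shows that the big Hecke algebra is Gorenstein there, unlike its weight two quotient.

Taking torsion submodules gives exact multiplicities.

\begin{cor}\label{corC}
\begin{enumerate}
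\item For any $p$, let $\mathfrak n\subset\bT$ be a maximal ideal whose representation $\bar\rho$ is absolutely irreducible. Then $\bV(\cH[\mathfrak n])\cong\bar\rho\otimes\bar\rho^*|_{G_p}$.
\item In the setting of Theorem \ref{thmB}, we have $\dim_k\bV(\cH_\m[\m])=2+r+s$.
\item In the same setting, every irreducible $\rho:\GS\to\GL_2(\overline\Q_p)$ lifting $\bar\chi_1\oplus\bar\chi_2$ arises from a prime $\mathfrak p$ of $\bT_\m$. After inverting $p$, the dual of $\bV(\cH_\m[\mathfrak p])$ is a $2\times2$ matrix algebra over the residue field of $\mathfrak p$.
\end{enumerate}
\end{cor}

\begin{rem}
The algebra $E$ is the endomorphism algebra of the universal bundle on the stack of Galois representations. So our results fit the conjectures in \cite[\S9]{EGH}, which describe cohomology by sheaves on that stack. We do not prove those conjectures in their derived form, because we describe cohomology only after setting $U_\ell=0$ and applying $\bV$. See \cite{Pas} for what $\bV$ retains. We also do not treat the quotients of $R$ of fixed weight and level studied in \cite{HWWE}.
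\end{rem}

\subsection{Fourier coefficients of cohomology classes}
A class in $H^1(Y_n,\mu_{p^k})$ is the $p^k$th root of a function, and its $q$-expansion is a big Witt vector. Its first $p$-typical component gives $\kappa$. This construction is modelled on the Kirillov model of \cite{CW}, which is built from the perfectoid disc at the cusp. The main difficulty in \cite{CW} is to prove injectivity.

Our observation is that injectivity follows from the unbounded denominators theorem of Calegari, Dimitrov, and Tang \cite{CDT}. If all Fourier coefficients of all Galois conjugates of a class vanish, then the corresponding root has bounded denominators. It is therefore a congruence modular function, and congruence classes are invisible to $\bV$. The theorem of \cite{CDT} has also been applied to roots of modular functions in \cite{RT}, to study rational torsion.

\subsection{From cohomology to $R=\bT$}
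The ring $R$ is the degree zero part of a graded deformation ring. We show that the graded Koszul complex of its relations is a resolution in degrees $0$ and $\pm1$. This makes $R$ Gorenstein and $E$ Cohen--Macaulay. On the automorphic side, Theorem \ref{thmA} shows that $\bE_\m$ is Cohen--Macaulay. The two algebras agree along the ordinary locus, and an argument in the style of linkage shows that they agree everywhere.

\subsection{Organization of the paper}
Section \ref{sec:setup} fixes conventions. Section \ref{sec:fourier} proves Theorem \ref{thmA}. Section \ref{sec:R}, which is independent of the previous two, studies $R$. Section \ref{sec:RT} proves Theorem \ref{thmB} and Corollary \ref{corC}.

\section{Modular curves and Colmez's functor}\label{sec:setup}

\subsection{Notation and conventions}
Fix embeddings of $\overline\Q$ in $\mathbb C$ and $\Cp$. We write $\varepsilon$ for the $p$-adic cyclotomic character, $\omega$ for its reduction, and $M^\vee$ for the Pontryagin dual. Put $n(b)=\sm1b01$ and $d(a)=\sm a001$. A subscript $\ell$ places a matrix in the $\ell$-component of $\GL_2(\mathbb A_f)$.

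Let $\cF$ be the ring of modular functions of all congruence levels that are holomorphic on the upper half plane and have cyclotomic Fourier coefficients. We use Shimura's action of $\GL_2(\mathbb A_f)$ on $\cF$ \cite[Ch.~6]{Shi}, made into a left action by the main involution. There is a faithful character $\psi$ of $\mathbb A_f/\widehat\Z$ such that, on $q$-expansions,
\begin{equation}\label{eq:action}
n(b)q^x=\psi(bx)q^x\quad(b\in\mathbb A_f),\qquad d(a)q^x=q^{x/a}\quad(a\in\Q_{>0}).
\end{equation}
For $u\in\widehat\Z^\times$, the matrix $d(u)$ acts on the coefficients by $\zeta\mapsto\zeta^u$. Put $Y_K=\Spec(\cF^K\otimes_\Q\overline\Q)$, and let $\overline Y_K$ be its compactification. The group $K_1(M)$ consists of the matrices congruent to $\sm**01$ modulo $M$. We always take $n\ge2$.

The Hecke operators are
\[
U_\ell=\sum_{j=0}^{\ell-1}n(j)_\ell\,d(\ell)_\ell,\quad
V_\ell=d(\ell)_\ell^{-1},\quad S_\ell=\sm\ell00\ell_\ell,\quad T_\ell=U_\ell+S_\ell V_\ell .
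\]
For $\ell\mid N$ we have $U_\ell V_\ell=\ell$. Hence $\cH$ is the image of the idempotent $e_N=\prod_{\ell\mid N}(1-\ell^{-1}V_\ell U_\ell)$. If $N>1$, then $e_N$ kills $H^0$. If $\pi_\ell$ is irreducible or a principal series, then $\ker U_\ell$ has dimension at most one on $\bigcup_j\pi_\ell^{K_1(\ell^j)}$. It has dimension one if $\pi_\ell$ is generic, spanned by the Kirillov function $1_{\Z_\ell^\times}$.

\subsection{The cohomology of the tower}
The group $\tH$ is divisible, $\tH[p^k]=\varinjlim H^1(Y_n,\Z/p^k)$, and $\tH$ is a union of admissible representations of $\GL_2(\Q_p)$. The cusp widths become divisible by arbitrary powers of $p$, so $\tH$ is the union of the images of the groups $H^1(\overline Y_n,\Q_p/\Z_p)$. Each of these maps to $\tH$ with finite kernel, because open subgroups of $\SL_2(\widehat\Z)$ have finite abelianization. It follows that
\[
\bT\subset\prod_\pi\overline\Q_p,\qquad \bE\subset\prod_\pi\End(\rho_\pi).
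\]
Here $\pi$ runs over the cuspidal representations of weight two unramified outside $S$, and $\rho_\pi$ is the Galois representation attached to $\pi$ in $H^1$. So $\bT$ is reduced and $\Z_p$-flat. By the Eichler--Shimura relation, $\bT$ is topologically generated by the values of a two-dimensional pseudorepresentation, for which $\bE$ is Cayley--Hamilton.

The next lemma is a form of the congruence argument in \cite{EP}.

\begin{lem}\label{lem:sc}
An element $e\in\bE$ that kills $\rho_\pi$ whenever $\pi_p$ is supercuspidal is zero.
\end{lem}

\begin{proof}
Let $\cO'=\Z_p[\mu_p]$, with fraction field $L$ and uniformizer $\varpi$. Choose $\beta\in M_2(\Z_p)$ whose characteristic polynomial is irreducible modulo $p$. Consider the character $1+p^ny\mapsto\psi(\mathrm{tr}(\beta y)/p)$ of $K(p^n)$. An irreducible smooth representation containing this character or its inverse is supercuspidal \cite[\S14.5]{BH}.

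Let $\mathcal L$ be the corresponding rank one $\cO'$-local system on $Y_n$. It is trivial on $Y_{n+1}$ and trivial modulo $\varpi$. Since $Y_n$ is an affine curve, $H^1(Y_n,\mathcal L\otimes L/\cO')$ is a quotient of $H^1(Y_n,\mathcal L\otimes L)$. So its image in $\tH\otimes\cO'$ is divisible and is killed by $e$. This image contains that of $H^1(Y_n,\varpi^{-1}\cO'/\cO')$. The sum of these images over $n$ is thus a divisible submodule containing all of the $\varpi$-torsion. Hence it is all of $\tH\otimes\cO'$.
\end{proof}

\subsection{Colmez's functor}
Let $\Lambda=\Z_p[[n(\Z_p)]]=\Z_p[[X]]$, where $X=n(1)_p-1$. Let $\mathcal P^+\subset\GL_2(\Q_p)$ be the monoid generated by $n(\Z_p)$, $d(\Z_p^\times)$, and $d(p)_p$. For a $\Lambda$-module $M$ killed by a power of $p$, put
\[
\cD(M)=\Hom_\Lambda(\Lambda[1/X],M)=\varprojlim(M\xleftarrow{X}M\xleftarrow{X}\cdots).
\]
Let $\ev:\cD(M)\to M$ be evaluation at $1$. A semilinear action of $\mathcal P^+$ on $M$ induces a unique semilinear action on $\cD(M)$ for which $\ev$ is equivariant. We write $\varphi$ for the action of $d(p)_p$. The functor $\cD$ is left exact, and it inverts any map whose kernel and cokernel are killed by $X$.

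Let $\Pi$ be a union of admissible smooth representations of $\GL_2(\Q_p)$ on $p$-power torsion groups. It is a union of representations of finite length \cite[Thm.~2.3.8]{Eme10}. Put
\[
\bD(\Pi)=\varinjlim_M\cD(M),\qquad
\bV(\Pi)=\big(W(\Cp^\flat)\otimes_\Lambda\bD(\Pi)\big)^{\varphi=1},
\]
where $M$ runs over the finitely generated $\Z_p[\mathcal P^+]$-submodules of $\Pi$. Here $X$ acts on $W(\Cp^\flat)$ as $\mu=[\epsilon]-1$, where $\epsilon=(\psi(p^{-i}))_{i\ge0}$. The local Galois action is $\sigma_\loc=\sigma\otimes d(\varepsilon(\sigma))$. The module $\cD(M)$ is the dual of $M^\vee[1/X]$, so $\bV$ is the covariant form of Colmez's functor.

\begin{thm}[{\cite[Ch.~IV]{Col}; see also \cite{Eme08,Bre}}]\label{thm:colmez}
Each $\cD(M)$ is an \'etale $(\varphi,\Gamma)$-module of finite length. The functor $\bV$ is exact and commutes with unions. We have $\bV(\Pi)=0$ if and only if $\SL_2(\Q_p)$ acts trivially on $\Pi$.
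\end{thm}

By Fontaine's equivalence, the $G_p$-submodules of $\bV(\Pi)$ correspond to the $(\varphi,\Gamma)$-submodules of $\bD(\Pi)$. Corresponding submodules have the same span over $W(\Cp^\flat)$.

\section{Fourier coefficients of cohomology classes}\label{sec:fourier}

\subsection{Kummer expansions}
Congruence modular functions have bounded denominators. So the $q$-expansion maps $\cF\otimes\overline\Q$ to the union of the rings $\cO_F((q^{1/M}))[1/p]$, for $F/\Q_p$ finite and $M\ge1$. Each of these is a localization of the regular local ring $\cO_F[[q^{1/M}]]$. Its Picard group is therefore trivial, and its unit group is
\[
F^\times\times q^{\Z/M}\times(1+q^{1/M}\cO_F[[q^{1/M}]]).
\]
The first two factors become divisible in the union. Thus Kummer theory gives a homomorphism
\[
\ex:\varinjlim_KH^1(Y_K,\mu_{p^k})\to\cU/\cU^{p^k},\qquad
\cU=\bigcup_M\big(1+q^{1/M}\cO_{\Cp}[[q^{1/M}]]\big).
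\]
It is equivariant for the substitutions \eqref{eq:action}. We regard it as a map on $\tH[p^k](1)$. The group $d(\Z_\ell^\times)$ acts trivially on $Y_n$ for $\ell\ne p$, so
\begin{equation}\label{eq:galois}
\ex\big(d(\varepsilon(\sigma))\sigma h\big)=\sigma\,\ex(h)\qquad(\sigma\in G_p).
\end{equation}

Let $\cW=\bigcup_jV^{-j}W(\cO_{\Cp})$ be the direct limit of the Witt vectors along Verschiebung. Each $u\in\cU$ is uniquely a product $\prod_{x>0}\mathrm{AH}(u_xq^x)$, where $\mathrm{AH}$ is the Artin--Hasse exponential and $u_x\in\cO_{\Cp}$. For $m\in\Q_{>0}$ prime to $p$, put
\[
w_m(u)=\sum_iV^i[u_{mp^i}]\in\cW .
\]
The coefficient of $q^{mp^i}$ in $\log u$ is $p^{-i}$ times the $i$th ghost component of $w_m(u)$. So $w_m$ is a homomorphism, and identities between the $w_m$ can be checked on logarithms.

For fixed $M$, the $w_m$ identify $1+q^{1/M}\cO_{\Cp}[[q^{1/M}]]$ with a product of copies of $V^{-j}W(\cO_{\Cp})$, where $j=v_p(M)$. The quotient $\cW/V^{-j}W(\cO_{\Cp})$ is torsion-free. Hence $u$ is a $p$th power if and only if every $w_m(u)$ lies in $p\cW$.

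We write $w_m(h)\in\cW/p^k$ for $w_m(\ex(h))$. For $h\in\tH[p^k](1)$, it vanishes unless $m$ is an integer.

\begin{lem}\label{lem:hecke}
Let $H'\subset\cH[p](1)$ be a subgroup stable under $\bT$ and $d(\Z_p^\times)$. If $w_1$ vanishes on $H'$, then $\ex$ vanishes on $H'$.
\end{lem}

\begin{proof}
For $\ell\ne p$, put $\delta=d(\ell)_p$. On $\tH$, the operator $d(\ell)_\ell\delta$ agrees with the rational matrix $d(\ell)$. By \eqref{eq:action},
\[
w_m(U_\ell\delta h)=\ell\,w_{m\ell}(h),\qquad w_m(V_\ell\delta^{-1}h)=w_{m/\ell}(h).
\]
For $\ell\mid N$ and $h\in H'$, this gives $w_{m\ell}(h)=0$. For $\ell\notin S$, it gives
\[
\ell\,w_{m\ell}(h)=w_m(T_\ell\delta h)-w_{m/\ell}(S_\ell\delta^2h).
\]
By induction on $m$, every $w_m$ vanishes on $H'$.
\end{proof}

\subsection{The functional $\kappa$}
Let $A_{\inf}=W(\cO_{\Cp}^\flat)$, and let $\theta:A_{\inf}\to W(\cO_{\Cp})$ be the ring map with $\theta([x])=[x^\sharp]$. It carries $\varphi$ to the Witt vector Frobenius and $\mu/\varphi^{-1}(\mu)$ to $V(1)$. Its kernel is $(\mu)$, and its cokernel is killed by $W(\m^\flat)$, where $\m^\flat$ is the maximal ideal of $\cO_{\Cp}^\flat$. See \cite[Lem.~3.4, Ex.~3.16, Lem.~3.23]{BMS}.

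We make $\cW$ an $A_{\inf}$-module by $x\cdot V^{-j}w=V^{-j}(\theta(\varphi^{-j}x)w)$. Then $V^{-1}$ is $\varphi$-semilinear, and $[\epsilon^b]\cdot V^i[a]=V^i[\psi(bp^i)a]$ for $b\in\Q_p$. Comparing with \eqref{eq:action}, we find that
\begin{equation}\label{eq:w1}
w_1(n(b)_ph)=[\epsilon^b]\cdot w_1(h),\qquad w_1(d(p)_ph)=V^{-1}w_1(h).
\end{equation}

\begin{lem}\label{lem:witt}
There is an isomorphism $\cD(\cW/p^k)\cong W_k(\Cp^\flat)(1)$ that is $\Lambda$-linear and $G_p$-equivariant, and that carries $V^{-1}$ to $\varphi$.
\end{lem}

\begin{proof}
Let $\mathcal A=\bigcup_j\varphi^j(\mu)^{-1}A_{\inf}/A_{\inf}$, and define
\[
\iota:\mathcal A\to\cW,\qquad \iota\big(x/\varphi^j(\mu)\big)=V^{-j}\theta(\varphi^{-j}x).
\]
This is well defined because $\theta(\mu/\varphi^{-1}\mu)=V(1)$ and $V(1)w=V(Fw)$. It is $A_{\inf}$-linear and injective, and it carries $\varphi$ to $V^{-1}$. Its cokernel is killed by $W(\m^\flat)$, since this ideal is preserved by $\varphi^{\pm1}$. In particular the cokernel is killed by $\mu$. Since $\sigma(\mu)/\mu\equiv\varepsilon(\sigma)\pmod\mu$, the map $\iota$ is $G_p$-equivariant on $\mathcal A(1)$.

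The kernel and cokernel of $\iota$ modulo $p^k$ are killed by $\mu$, so $\iota$ induces an isomorphism on $\cD$. Finally, $\mathcal A/p^k=W_k(\Cp^\flat)/W_k(\cO_{\Cp}^\flat)$. Applying $\cD$ to this gives $W_k(\Cp^\flat)$, because $W_k(\cO_{\Cp}^\flat)$ is $\mu$-adically complete.
\end{proof}

Apply $\cD$ to $w_1$ and cancel the Tate twists. By \eqref{eq:galois} and \eqref{eq:w1}, we obtain a $\Lambda$-linear, $\varphi$-equivariant map
\[
\kappa^\flat:\bD(\cH[p^k])\to W_k(\Cp^\flat),\qquad
\kappa^\flat\circ d(\varepsilon(\sigma))\sigma=\sigma\circ\kappa^\flat .
\]
Extend it $W(\Cp^\flat)$-linearly and take $\varphi$-invariants. This gives a map $\bV(\cH[p^k])\to\Z/p^k\cong p^{-k}\Z_p/\Z_p$. These maps are compatible as $k$ varies, and they define $\kappa$. By construction,
\begin{equation}\label{eq:inv}
\kappa(\sigma_\loc\sigma v)=\kappa(v)\qquad(\sigma\in G_p).
\end{equation}

\subsection{Classes with trivial expansion}
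We use the following theorem.

\begin{thm}[{\cite[Thm.~1.0.1, Rem.~6.3.1]{CDT}}]\label{thm:ubd}
Consider a modular form for a finite index subgroup of $\SL_2(\Z)$ that is holomorphic on the upper half plane and meromorphic at the cusps. If its expansion lies in $\cO_F[[q^{1/M}]]$ for a number field $F$, then it is modular for a congruence subgroup.
\end{thm}

\begin{prop}\label{prop:ubd}
Let $H'\subset\tH[p](1)$ be a subgroup stable under $G_\Q$ and $d(\Z_p^\times)$. If $\ex$ vanishes on $H'$, then $XH'=0$.
\end{prop}

\begin{proof}
Represent $h\in H'$ by a $\mu_p$-torsor on $Y_n$. Let $Y^\circ$ be the component on which the $q$-expansion is defined, and put $t=q^{1/p^n}$. Since $Y^\circ$ is affine, the torsor over it carries a non-zero regular function $z$ on which $\mu_p$ acts by the standard character. Then $f=z^p$ is regular on $Y^\circ$. We scale $z$ so that its expansion has leading coefficient $1$. The torsor and the coefficients of $f$ and $z$ are defined over a number field $F$.

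We claim that $z$ has bounded denominators. The coefficients of $f$ lie in $\cO_F[1/D]$ for some integer $D$. By the binomial series, those of $z$ lie in $\cO_F[1/pD]$. So it is enough to bound them at each finite place $v$ separately.

Let $\ell$ be the residue characteristic of $v$. Over $A_v=\cO_{F_v}((t))[1/\ell]$, the torsor is given by the $p$th root of a unit $ct^bu$, with $c\in F_v^\times$ and $u\in1+t\cO_{F_v}[[t]]$. Thus $f=ct^bug^p$ for some $g\in A_v$. If $\ell\ne p$, then $u^{1/p}$ has integral coefficients. If $\ell=p$, choose $\sigma\in G_\Q$ carrying $v$ to our fixed place. The operator $d(\varepsilon(\sigma))\sigma$ acts on expansions by applying $\sigma$ to the coefficients, and $\ex(d(\varepsilon(\sigma))\sigma h)=0$. So again $u^{1/p}$ has integral coefficients. In both cases $z=(ct^b)^{1/p}u^{1/p}g$ is bounded at $v$. This proves the claim.

Apply Theorem \ref{thm:ubd} to the product of $z$, a non-zero integer, and a power of $\Delta$. It shows that $h|_{Y^\circ}$ is a congruence character of the fundamental group. The group $d(\Z_p^\times)$ permutes the components of $Y_n$ transitively, so the same holds on every component.

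A congruence character is the product of a character at $p$ and a character away from $p$. After raising the level at $p$, we may assume that the first is trivial. On each component, $h$ then comes from the deck group of a cover $Y_{K_pK'^p}\to Y_{K_pK^p}$. The element $n(1)_p$ commutes with this deck group and preserves all components. Hence it fixes $h$.
\end{proof}

\subsection{Deducing Theorem \ref{thmA}}
Put $\cV=\bV(\cH)$. It is a discrete module over the profinite ring $\bE$. So it suffices to show that both kernels of the pairing vanish.

\emph{The kernel in $\cV$.} Let $\cV'$ be the group of $v\in\cV[p]$ with $\kappa(\bE v)=0$. It is stable under $\bE$. It is also stable under the local action, since $\kappa(e\sigma_\loc v)=\kappa(\sigma^{-1}ev)$ by \eqref{eq:inv}. So it corresponds to an $\bE$-stable $(\varphi,\Gamma)$-submodule $\bD'\subset\bD(\cH[p])$ on which $\kappa^\flat$ vanishes.

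Let $H'=\ev(\bD')\subset\cH[p]$. It is stable under $\bE$ and $d(\Z_p^\times)$, and $w_1$ vanishes on $H'(1)$. By Lemma \ref{lem:hecke} and Proposition \ref{prop:ubd}, we have $XH'=0$. But $X$ is invertible on $\bD'$, so $H'=XH'=0$. Every value of a homomorphism in $\bD'$ lies in $H'$. Therefore $\bD'=0$ and $\cV'=0$.

\emph{The kernel in $\bE$.} Suppose that $\kappa(e\cV)=0$. By \eqref{eq:inv}, we have $\kappa(e'e\cV)=0$ for every $e'$ in the image of $\bT[G_p]$.

Let $\pi$ be such that $\pi_p$ is supercuspidal. Let $\cH_\pi\subset\cH$ be the image of the part of $e_N\varinjlim H^1(\overline Y_n,\Q_p)$ belonging to $\pi$ and its conjugates over $\Q_p$. It is divisible, and $\SL_2(\Q_p)$ acts non-trivially on it. By Theorem \ref{thm:colmez}, the subgroup $\cV_\pi=\bV(\cH_\pi)\subset\cV$ is non-zero and divisible.

The algebra $\bE$ acts on $\cV_\pi$ through its image $\bE_\pi$ in $\End(\rho_\pi)$, which is an order in a simple $\Q_p$-algebra. By local-global compatibility \cite{Sai}, $\rho_\pi|_{G_p}$ is absolutely irreducible. So the image of $\bT[G_p]$ has finite index in $\bE_\pi$. As $\cV_\pi$ is divisible, it follows that $\kappa(\bE e\cV_\pi)=0$. Hence $e\cV_\pi=0$ by the first part. A non-zero two-sided ideal of $\bE_\pi$ contains a power of $p$, so $\bE_\pi$ acts faithfully on $\cV_\pi$. Thus $e$ kills $\rho_\pi$, and $e=0$ by Lemma \ref{lem:sc}. \qed

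\section{The structure of the pseudodeformation ring}\label{sec:R}

In this section $p$ is any odd prime. We use the following input.

\begin{thm}[{Zhang \cite[Thms.~1.2.1, 1.2.6]{Zha}}]\label{thm:zhang}
We have $\dim R=4$. If $\bar\chi|_{G_p}\ne\omega^{\pm1}$, then the modular points are Zariski dense in $\Spec R$.
\end{thm}

\subsection{A graded presentation}
Let $c_\infty$ be a complex conjugation. The idempotents $(1\pm c_\infty)/2$ make $E$ into a generalized matrix algebra $\sm RBCR$, which is finite over $R$; see \cite[\S1.4]{BC} and \cite{Che,WE18}. Put
\[
A=\mathrm{Sym}_R(B\oplus C)/(b\otimes c-bc),
\]
graded by $\deg B=1$ and $\deg C=-1$. By \cite[Props.~1.3.9, 1.3.13]{BC}, we have
\[
A_0=R,\qquad A_1=B,\qquad A_{-1}=C,
\]
and $A$ classifies the representations of $E$ adapted to the idempotents. The completion of $A$ at its graded maximal ideal is $\widehat A=\prod_nA_n$. It therefore classifies the lifts of $\bar\rho=\bar\chi_1\oplus\bar\chi_2$ in which $c_\infty$ is diagonal.

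Let $g=\dim H^1(\GS,k)$. Take variables $a_1,\dots,a_{2g}$ of degree $0$, $b_1,\dots,b_r$ of degree $1$, and $c_1,\dots,c_s$ of degree $-1$. Let $P_n$ be the degree $n$ part of $\cO[[a,b,c]]$, and put $P=\bigoplus_nP_n$. Then $P_0=\cO[[a_h,b_ic_j]]$ is a local ring of dimension $2g+r+s$. Let $\m_0$ be its maximal ideal. The next proposition is a graded form of Mazur's obstruction theory; compare \cite{WE20}.

\begin{prop}\label{prop:pres}
The graded ring $A$ is the quotient of $P$ by homogeneous elements of $\m_0P$. We may take $2g-2$ of them in degree $0$, $r-1$ in degree $1$, and $s-1$ in degree $-1$. In particular, $B$ and $C$ are minimally generated by $r$ and $s$ elements.
\end{prop}

\begin{proof}
Grade $\ad\bar\rho$ so that its parts of degree $0$, $1$, and $-1$ are $k^2$, $\bar\chi$, and $\bar\chi^{-1}$. Every class in $H^1(\GS,\ad\bar\rho)$ has a unique representative that vanishes at $c_\infty$. So this group is the tangent space of $\widehat A/p$. Homogeneous lifts of a dual basis give a graded surjection $\cO[[a,b,c]]\to\widehat A$. Its kernel $J$ lies in $(p)+\mathfrak M^2$, where $\mathfrak M$ is the maximal ideal.

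Consider a non-zero functional on the degree $n$ part of $J/\mathfrak MJ$. It defines a graded extension of $\widehat A$ by $k$. Lift the entries of the universal representation to this extension by homogeneous elements. The resulting obstruction cocycle takes values in the degree $n$ part of $\ad\bar\rho$. Its class is non-zero: otherwise the representation would lift, with $c_\infty$ diagonal after conjugation, and the extension would split. This is impossible since $J\subset(p)+\mathfrak M^2$; see \cite[\S1.6]{Maz}.

So the number of relations of degree $n$ is at most the dimension of $H^2$ of the degree $n$ part of $\ad\bar\rho$. By Tate's Euler characteristic formula, these dimensions are $2g-2$, $r-1$, and $s-1$ for $n=0,1,-1$. If there are fewer relations, we add zeros. Homogeneous elements of $(p)+\mathfrak M^2$ of these degrees lie in $\m_0P$.
\end{proof}

\subsection{Depth and duality}
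The following computation for Segre products is classical \cite{GW}.

\begin{lem}\label{lem:segre}
For $-r<n<s$, the $P_0$-module $P_n$ has depth $2g+r+s$. Moreover, $\depth P_s\ge2g+s+1$ and $\depth P_{-r}\ge2g+r+1$.
\end{lem}

\begin{proof}
The sequence $p,a_1,\dots,a_{2g}$ is regular, so we may work with $k[b,c]$. The ideal generated by the $b_ic_j$ is $(b)\cap(c)$. By the Mayer--Vietoris sequence, its local cohomology in degrees $i<r+s-1$ is $H^i_{(b)}\oplus H^i_{(c)}$. The first summand is non-zero only for $i=r$, and it lies in graded degrees $\le-r$. The second is non-zero only for $i=s$, and it lies in graded degrees $\ge s$.
\end{proof}

\begin{thm}\label{thm:CM}
The $R$-modules $R$, $B$, and $C$ have depth $4$. The ring $R$ is Gorenstein. It is a complete intersection if and only if $\min(r,s)=1$.
\end{thm}

\begin{proof}
Let $K_\bullet$ be the graded Koszul complex over $P$ of the relations in Proposition \ref{prop:pres}. Its length is $e=2g+r+s-4$. Let $K^{(j)}$ be its part of degree $j\in\{0,\pm1\}$. Then $K^{(j)}_i$ is a sum of modules $P_{j-u+v}$, where
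\[
u+v+w=i,\qquad 0\le u\le r-1,\quad 0\le v\le s-1,\quad 0\le w\le2g-2.
\]
We claim that $\depth K_i^{(j)}\ge i+4$. If $-r<j-u+v<s$, this follows from Lemma \ref{lem:segre} and $i\le e$. If $j-u+v=s$, then $u=0$, so $i\le2g+s-3$ and the lemma again applies. The case $j-u+v=-r$ is symmetric.

The homology groups of $K^{(j)}$ are finite $R$-modules. By Theorem \ref{thm:zhang}, we may choose $x_1,\dots,x_4\in\m_0$ lifting a system of parameters of $R$. The tensor product of $K^{(j)}$ with the Koszul complex on $x$ has homology of finite length, and its $i$th term has depth at least $i$. By the acyclicity lemma \cite[Lem.~1.8]{PS}, it is exact in positive degrees. By Nakayama's lemma, $K^{(j)}$ is then a resolution of $A_j$, and $x$ is a regular sequence on $A_j$. This proves the first assertion.

Suppose that $r=1$. Then $P_0$ is regular of dimension $2g+s+1$, and $R$ is cut out by $(2g-2)+(s-1)$ elements. So $R$ is a complete intersection. The case $s=1$ is the same.

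Now let $r,s\ge2$. The canonical module of $P_0$ is $P_{s-r}$ \cite{GW}. The terms of $K^{(0)}$ are sums of maximal Cohen--Macaulay modules $P_n$, with $-r<n<s$. For such $n$, multiplication gives an isomorphism
\[
P_{s-r-n}\xrightarrow{\ \sim\ }\Hom_{P_0}(P_n,P_{s-r}).
\]
Indeed, both sides are reflexive, and they agree where some $b_ic_j$ is invertible. The complement of that locus has codimension $r+s-1\ge2$. So $\mathrm{RHom}_{P_0}(R,P_{s-r})$ is the degree $s-r$ part of $\Hom_P(K_\bullet,P)$. The generator of $K_e$ has degree $r-s$. By the self-duality of the Koszul complex, this part is $K^{(0)}[-e]$. Hence the canonical module of $R$ is $R$.

It remains to show that $R$ is not a complete intersection. Let $K'$ be the degree zero part of the Koszul complex on the relations of degree $\pm1$, and write $H_0(K')=P_0/I'$. Since $K^{(0)}$ is a resolution, so is $K'$, and the relations of degree zero form a regular sequence on $P_0/I'$. So it suffices to treat $P_0/I'$, which has dimension $2g+2$.

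The differentials of $K'$ vanish modulo $\m_0$, and $K'_1=P_{-1}^{r-1}\oplus P_1^{s-1}$. Thus $I'$ needs $s(r-1)+r(s-1)$ generators. Write $P_0$ as a quotient of a power series ring over $\cO$ in $2g+rs$ variables. The preimage of $I'$ has height $rs-1$. Its number of generators exceeds this by at least $(r-1)(s-1)>0$.
\end{proof}

The quotient $R/BC$ classifies pairs of characters lifting the $\bar\chi_i$ \cite[Prop.~1.5.1]{BC}, so it has dimension $3$. At a prime $\fq\not\supset BC$ we have $E_\fq\cong M_2(R_\fq)$. This applies to all minimal primes of $R$, since $R$ is Cohen--Macaulay of dimension $4$.

\section{Comparison with the Hecke algebra}\label{sec:RT}

We keep $p$ odd. There are natural surjections $R\to\bT_\m$ and $E\to\bE_\m$. Let $\fa$ be the kernel of the first.

\subsection{The depth of $\bE_\m$}
The next proof uses a dimension count in the manner of Gee and Newton \cite{GN}.

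\begin{prop}\label{prop:depth}
If $N>1$, then $\bE_\m$ is zero or has depth $4$ over $R$.
\end{prop}

\begin{proof}
Let $K=K(p^2)$, and put $\Omega=\cO[[K]]$. We first show that $\cH_\m^\vee$ is finite and free over $\Omega$. Since $e_N$ kills $H^0$, the Hochschild--Serre spectral sequence gives
\[
H^i(K,\cH[p])=e_N\varinjlim_jH^{i+1}(Y_{KK_1(N^j)},\F_p).
\]
This vanishes for $i>0$. As $\cH$ is divisible, $\cH_\m^\vee$ is projective.

For $i=0$, the right side is the reduction of the analogous torsion-free group with $\Z_p$-coefficients. The $\m$-part of that group has finite rank. Indeed, $\bar\rho$ determines the Swan conductors away from $p$, so only finitely many cuspidal or Eisenstein eigensystems contribute. Each contributes a finite rank after applying $e_N$. Thus $\cH_\m^\vee$ is finitely generated.

Let $x_1,\dots,x_4$ be a system of parameters of $R$, and let $L_\bullet$ be its Koszul complex on $\cH_\m^\vee$. Each $\Pi_i=H_i(L_\bullet)^\vee$ is an admissible representation killed by a power of $p$. By Theorems \ref{thmA} and \ref{thm:colmez}, $\bV(\Pi_i)$ is dual to the Koszul homology $H_i(x;\bE_\m)$. This is finite, since $\bE_\m$ is finite over $R$. So $\Pi_i$ has a subrepresentation of finite length such that $\SL_2(\Q_p)$ acts trivially on the quotient.

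The dual of that quotient has canonical dimension at most $1$. The same holds for representations of finite length: their $K(p^n)$-invariants have length $O(p^n)$, as one sees directly for principal series and by \cite{Mor} for supersingular representations. The ring $\Omega$ is Auslander regular of dimension $5$ \cite{Ven}. Hence each $H_i(L_\bullet)$ has grade at least $4$.

Suppose that $i\ge1$ is maximal with $H_i(L_\bullet)\ne0$. Then $H_i(L_\bullet)$ lies in the cokernel of $L_{i+1}\to L_i$, which has projective dimension at most $3$. Over an Auslander regular ring, such a module has no non-zero submodule of grade at least $4$. This is a contradiction. So $\Pi_i=0$, and therefore $H_i(x;\bE_\m)=0$, for all $i>0$.
\end{proof}

\subsection{Modular and ordinary points}
A closed point $x$ of $\Spec R[1/p]$ is \emph{modular} if its representation $\rho_x$ is a twist of the one attached to a cuspidal eigenform of weight at least $2$. Such points lie in $\Spec\bT_\m$. This is because forms of every weight occur in completed cohomology \cite{Eme06}, and because $\Spec\bT$ is stable under twisting, the characters of finite order being Zariski dense.

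\begin{lem}\label{lem:smooth}
Let $x$ be modular. If $\rho_x|_{G_p}$ is reducible, or if $\bar\chi|_{G_p}=1$, then $R_x$ is regular.
\end{lem}

\begin{proof}
We recall the standard argument; compare \cite{All}. After twisting, we may assume that $\rho_x$ comes from an eigenform. If it were induced from the quadratic subfield of $\Q(\mu_p)$, then $\rho_x|_{G_p}$ would be irreducible and $\bar\chi$ would be ramified at $p$. So it is not, and $H^1_f(\Q,\ad^0\rho_x)=0$ by Newton--Thorne \cite{NT}.

The Greenberg--Wiles formula then gives $H^1_f(\Q,\ad^0\rho_x(1))=0$. The local components of the eigenform are generic, so $H^2(\Q_\ell,\ad^0\rho_x)=0$ for all $\ell$. By Poitou--Tate duality, $H^2(\GS,\ad^0\rho_x)=0$. We also have $H^2(\GS,\Q_p)=0$. Hence the deformation ring of $\rho_x$ is formally smooth, and this ring is the completion of $R_x$.
\end{proof}

\begin{thm}[{Skinner--Wiles \cite{SW}, Pan \cite[Thm.~5.1.1]{Pan}}]\label{thm:pan}
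Assume that $\bar\chi|_{G_p}\ne1$.
\begin{enumerate}
\item Let $R'$ be a quotient of $R$ over which the pseudorepresentation of $G_p$ is a sum of characters $\psi_i$ lifting the $\bar\chi_i$. Then $R'$ is finite over the weight algebra $\cO[[(1+p\Z_p)^2]]$, acting through the restrictions of the $\psi_i$ to inertia.
\item Suppose that $\rho_x$ is irreducible and $\rho_x|_{G_p}\cong\sm{\psi_1}*0{\psi_2}$. If $\psi_i=\varepsilon^{a_i}$ on an open subgroup of inertia, for integers $a_1>a_2$, then $x$ is modular.
\end{enumerate}
\end{thm}

Part (1) is stated in \cite{Pan} with fixed determinant. Since $p$ is odd, the form above follows by twisting.

\subsection{The linkage argument}

\begin{prop}\label{prop:link}
Assume that $\bar\chi^{-1}|_{G_p}\ne1,\omega$, that $N>1$, and that $s\ge2$. Then $\fa=0$.
\end{prop}

\begin{proof}
Since $\bar\chi|_{G_p}\ne1$, we may take the idempotents of $E$ in the image of $R[G_p]$. They are conjugate to the previous ones, so $B$ and $C$ do not change up to isomorphism. Let $C_p\subset C$ be the submodule generated by the entries of $G_p$. Then $\Hom_R(C_p,k)$ embeds in $H^1(G_p,\bar\chi^{-1})$ \cite[Thm.~1.5.5]{BC}, which is one-dimensional. So $C_p=Rc_p$ for some $c_p$. Let $C_\bT$ be the image of $C$ in $\bE_\m$, and put
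\[
Q=C/Rc_p,\qquad Q_\bT=C_\bT/Rc_p.
\]
We have $Q\ne0$, because $s\ge2$.

\emph{Step 1: If $\fq$ is in the support of $Q$ and $\dim R/\fq\ge3$, then $\fq\not\supset BC$.}
Suppose otherwise. Then $R/\fq$ is a component of $R/BC$, and it carries characters $\chi_1,\chi_2$. A non-zero map from $Q$ to the residue field of $\fq$ gives a non-zero cocycle for $\chi_2/\chi_1$ that vanishes on $G_p$. It is not a coboundary, because $\bar\chi|_{G_p}\ne1$.

The field $F_\infty$ cut out by $\chi_2/\chi_1$ is the cyclotomic $\Z_p$-extension of an abelian field $F$. The cocycle restricts to a non-zero equivariant homomorphism on $G_{F_\infty}$ that is trivial at all primes above $p$. It therefore factors through the Galois group of the maximal abelian pro-$p$ extension of $F_\infty$ unramified outside $N$. This group is torsion over $\Z_p[[\mathrm{Gal}(F_\infty/F)]]$, by Iwasawa's theorem and because the primes dividing $N$ are finitely decomposed. But $\chi_2/\chi_1$ embeds that ring in $R/\fq$. This is a contradiction.

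\emph{Step 2: For such $\fq$, we have $\dim R/\fq=3$ and $Q_\fq=(Q_\bT)_\fq$.}
At any prime in the support of $Q$ that does not contain $BC$, the module $C$ is free of rank one and $c_p$ vanishes in its fibre. So the representation at that prime is irreducible, and its restriction to $G_p$ is upper triangular. Applying this to $\fq$, Theorem \ref{thm:pan}(1) shows that $R/\fq$ is finite over the weight algebra. Hence it has dimension $3$ and dominates weight space.

The weights in Theorem \ref{thm:pan}(2) are Zariski dense. So $\Spec R/\fq$ has a point $x$ of such a weight that lies outside the reducible locus. This point is modular, and $R_x$ is regular by Lemma \ref{lem:smooth}. The localization $(\bE_\m)_x$ is a non-zero quotient ring of $E_x=M_2(R_x)$. By Proposition \ref{prop:depth} it is free over $R_x$, so it equals $E_x$. Localizing further at $\fq$ proves the claim.

\emph{Step 3: The map $Q\to Q_\bT$ is an isomorphism.}
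By Step 2, $\dim Q\le3$. So $c_p:R\to C$ is surjective, and hence bijective, at each minimal prime. As $R$ is Cohen--Macaulay, we obtain an exact sequence
\begin{equation}\label{eq:Q}
0\to R\xrightarrow{c_p}C\to Q\to0.
\end{equation}
By Theorem \ref{thm:CM}, $\depth Q\ge3$. Every associated prime of $Q$ thus has dimension $3$. The surjection $Q\to Q_\bT$ is injective at these primes by Step 2, so it is injective.

\emph{Step 4: Conclusion.}
The module $C_\bT$ is a direct summand of $\bE_\m$, so it is maximal Cohen--Macaulay by Proposition \ref{prop:depth}. Since $R$ is Gorenstein, $\Ext^1_R(C_\bT,R)=0$. By \eqref{eq:Q}, the map $C_\bT\to Q_\bT\cong Q$ lifts to a map $C_\bT\to C$. Let $\Phi$ be the composite $C\to C_\bT\to C$. Then $\fa\Phi=0$, and
\[
\Phi(y)=y-\lambda(y)c_p\qquad(y\in C)
\]
for some $\lambda\in\Hom_R(C,R)$.

If $\lambda(c_p)$ were a unit, then \eqref{eq:Q} would split. This is impossible, because $Q$ is non-zero of dimension $3$ and $C$ has depth $4$. So $\Phi(c_p)$ is a unit multiple of $c_p$. Hence $\fa c_p=0$, and $\fa=0$ by \eqref{eq:Q}.
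\end{proof}

\subsection{Deducing Theorem \ref{thmB} and Corollary \ref{corC}}

\begin{proof}[Proof of Theorem \ref{thmB}]
We first show that $\fa=0$.

Suppose that $\bar\chi|_{G_p}=1$. By Theorem \ref{thm:zhang}, the modular points are dense, so $\fa$ is nilpotent. By Lemma \ref{lem:smooth}, $R$ is generically reduced. Being Cohen--Macaulay, it is reduced. Hence $\fa=0$.

Suppose that $\bar\chi|_{G_p}\ne1$. Our hypothesis on $p$ lets us order the characters so that $\bar\chi^{-1}|_{G_p}\ne\omega$. Let $S'$ be obtained from $S$ by adding two primes that split completely in the field cut out by $\bar\chi$ and $\omega$. By Poitou--Tate duality, $H^2(G_{\Q,S'},\bar\chi^{-1})\ne0$, so the value of $s$ for $S'$ is at least $2$. Proposition \ref{prop:link} now identifies the pseudodeformation ring $R_{S'}$ with its Hecke algebra. In particular $R_{S'}$ is reduced, and the points $\rho_\pi$ of weight two are dense in each of its components.

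The ring $R$ is a quotient of $R_{S'}$, and both are Cohen--Macaulay of dimension $4$. So each component of $\Spec R$ is a component of $\Spec R_{S'}$. It follows that $R$ is generically reduced, and hence reduced. The points $\rho_\pi$ on its components are unramified outside $S$, so they lie in $\Spec\bT_\m$. They are dense, and therefore $\fa=0$.

At each minimal prime of $R=\bT_\m$, the algebra $E$ is a matrix algebra over a field and $\bE_\m$ is non-zero. So $E\to\bE_\m$ is injective at these primes. It is then injective, because $E$ is maximal Cohen--Macaulay. The remaining assertions follow from Theorems \ref{thmA} and \ref{thm:CM}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
The local factors of $\bT$ are noetherian, as they are quotients of pseudodeformation rings \cite{Che}. For an ideal $I$ of such a factor, Theorem \ref{thmA} and the exactness of $\bV$ identify the dual of $\bV(\cH[I])$ with the corresponding factor of $\bE/I\bE$.

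In (1), this quotient is $\End(\bar\rho)$ by \cite[Thm.~2.22]{Che}, and the trace pairing gives the result. In (2), it is $E/\m E$, which has dimension $2+r+s$ by Proposition \ref{prop:pres}. In (3), the representation $\rho$ defines a prime $\mathfrak p\not\supset BC$ of $R=\bT_\m$, and $E_{\mathfrak p}\cong M_2(R_{\mathfrak p})$.
\end{proof}

\end{document}
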